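\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}{Condition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\D}{\mathrm{d}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\he}{\hat\epsilon}
\newcommand{\vp}{\varphi}

\begin{document}
\title{Universality for the shifted QR algorithm to compute all the eigenvalues of a random matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the running time of the tridiagonal QR algorithm with Wilkinson's shift, run with deflation until the whole spectrum is found, for real Wigner matrices and unitary invariant ensembles. At tolerance $N^{-\alpha}$, $\alpha>4$, it takes $(\kappa+o(1))N$ iterations. The constant $\kappa$ is universal and solves an explicit equation involving two consecutive gaps of the sine process. The histogram of the $N-1$ deflation times also has a universal limit.
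\end{abstract}

\section{Introduction}

The title of \cite{PDM} asks how long it takes to compute the eigenvalues of a random symmetric matrix. The experiments in that paper concern the Toda algorithm and the QR algorithm, with and without shifts. They indicate that the time of the first deflation has universal statistics. Similar behavior was then observed for other algorithms in \cite{DMOT}.

The first proof of such a statement is in \cite{DT}, where the time that the Toda algorithm needs to find the largest eigenvalue is shown to be governed by the top gap of the spectrum. The method was extended to the power methods and unshifted QR in \cite{DT2}; see \cite{PT} for linear solvers. These results on eigenvalue algorithms concern one eigenvalue and do not allow shifts. The analysis of a complete run with deflation is described in \cite{DT} as out of reach.

The QR algorithm is used in practice with Wilkinson's shift. It always converges \cite{Wil}, at least linearly \cite{HP}, so that $O(N\log\epsilon^{-1})$ iterations give all the eigenvalues of an $N\times N$ matrix to accuracy $\epsilon$. The convergence is usually, though not always, cubic \cite{LST}. For shifting strategies for nonsymmetric matrices see \cite{BGS}. Experience is much better than the bound just quoted: about two iterations per eigenvalue, or somewhat fewer, suffice \cite{Par,Dem}. To our knowledge the asymptotic number of iterations per eigenvalue has not been determined for any of the standard ensembles. The difficulty is that each shift depends on all the earlier ones, and the distribution of the iterates is unknown even when the input is Gaussian.

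In this paper we compute this number and prove that it is universal. Section~\ref{s:main} states the result and Section~\ref{s:origin} explains the formula. As in \cite{DT}, we isolate conditions on the input matrix that hold with high probability (Section~\ref{s:rmt}) and then estimate the algorithm deterministically (Section~\ref{s:qr}). The local eigenvalue statistics enter in Section~\ref{s:prob}. The real Wigner ensembles (WE, $\beta=1$) and unitary invariant ensembles (IE, $\beta=2$) that we treat are defined in Appendix~\ref{s:ens}. They include GOE, GUE and symmetric matrices of random signs.

\subsection{Main result}\label{s:main}

Let $H$ have eigenvalues $\lambda_1\le\dots\le\lambda_N$. Reduce it to a real symmetric tridiagonal matrix $J$ by a unitary similarity that fixes $e_1$, as in the Householder or Lanczos reduction. Denote the diagonal entries of $J$ by $a_1,a_2,\dots$ and the off-diagonal entries by $b_1,b_2,\ldots\ge0$. We write the algorithm in its QL form \cite{Par}, which is QR with the indices reversed. One \emph{step}, in exact arithmetic, is as follows.
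\begin{itemize}
\item Let the shift $s$ be the eigenvalue of the leading $2\times2$ block of $J$ that is nearest to $a_1$. Ties are broken arbitrarily.
\item Factor $J-s=\mathsf Q\mathsf L$, with $\mathsf Q$ orthogonal and $\mathsf L$ lower triangular, and replace $J$ by $J'=\mathsf L\mathsf Q+s$.
\item If $b_1'\le\epsilon$, record $a_1'$ as an eigenvalue and \emph{deflate}, that is, delete the first row and column.
\end{itemize}
The algorithm stops when the matrix has order one. A \emph{stage} consists of the steps after one deflation, or from the start, up to and including the next deflation. Its length is a \emph{deflation time}. The sum $T=T_\epsilon(H)$ of the $N-1$ deflation times is the total number of steps.

\begin{definition}[Scaling region]
We let $N\to\infty$ with $\log\epsilon^{-1}/\log N\to\alpha$, where $4<\alpha<\infty$.
\end{definition}

Let $(g_i)_{i\in\mathbb Z}$ be the stationary sequence of gaps of the $\mathrm{Sine}_\beta$ process of density one. For $\theta>0$ put
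\begin{equation}\label{e:nu}
\nu(\theta,g,g')=\min\big\{n\ge1:\ \theta\,(3^ng+(3^n-1)g')\ge\alpha-1\big\},\qquad f(\theta)=\mathbb E\,\nu(\theta,g_0,g_1)-1 .
\end{equation}
The function $f$ is finite, continuous and nonincreasing, and $f(0+)=\infty$. It therefore has a unique fixed point $\theta_*=\theta_*(\alpha,\beta)>0$:
\begin{equation}\label{e:fixed}
\theta_*=\sum_{n\ge1}\mathbb P\Big(3^ng_0+(3^n-1)g_1<\frac{\alpha-1}{\theta_*}\Big).
\end{equation}

\begin{theorem}[Universality for the total running time]\label{t:main}
Let $H$ be distributed according to any WE or IE, and let $(\epsilon,N)$ be in the scaling region. Then
\[
\frac TN\longrightarrow\kappa_\beta(\alpha):=1+\theta_*\qquad\text{in probability.}
\]
Moreover, for every $n\ge1$, the proportion of the deflation times that equal $n$ converges in probability to $\mathbb P(\nu(\theta_*,g_0,g_1)=n)$.
\end{theorem}

The limits depend neither on the distribution of the entries nor on the global density of the eigenvalues. The proof also shows in what order the eigenvalues are found.

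\begin{proposition}[The course of the computation]\label{p:course}
In the same setting, the following holds with probability tending to one: throughout the run, the indices of the computed eigenvalues form an interval, up to $N^{1/2}$ exceptions. Uniformly in $p\in[0,1]$, the first $pN$ eigenvalues take $(p\,\kappa_\beta(\alpha)+o(1))N$ steps, in probability. In particular the run uses $(\kappa_\beta(\alpha)/2+o(1))N^2$ plane rotations.
\end{proposition}

\begin{remark}
The theorem concerns the algorithm exactly as described. Deflation takes place at the end of the matrix that contains the starting vector $e_1$, and only $b_1$ is tested, once after each step. We do not treat deflation at the other end or splitting at interior entries. Nor do we determine the fluctuations of $T$ itself beyond the order $o(N)$.
\end{remark}

\subsection{The origin of the constant}\label{s:origin}

This subsection is heuristic and is not used later. A step divides the weight of $\lambda$ in the spectral measure of $(J,e_1)$ by $(\lambda-s)^2$, and a deflation cancels the last such factor. The other shifts act as attracting logarithmic charges. They sit at the computed eigenvalues, so the algorithm moves from each eigenvalue to its neighbor.

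Suppose that there are $\theta$ charges per computed eigenvalue. Their field is a harmonic sum, of size $\theta\log N$. The next three weights are then in the ratio $1:N^{-2\theta g}:N^{-2\theta(g+g')}$, where $g,g'$ are the next two normalized gaps. The error of Wilkinson's shift, in units of the spacing, is the third weight. Hence $n$ steps turn the exponent $\theta g$ into $\theta(3^ng+(3^n-1)g')$, and deflation occurs when this reaches $\alpha-1$. The stage leaves $\nu-1$ new charges, and consistency gives \eqref{e:fixed}.

For $N=1000$ and $\epsilon=10^{-16}$ we have $\alpha=16/3$, and only the first term of \eqref{e:fixed} is significant. For $\beta=1$ the variable $3g_0+2g_1$ has mean $5$ and standard deviation about $1.7$. A rough evaluation, treating it as normal, gives $\kappa\approx1.7$, in line with practical experience. For large $\alpha$, \eqref{e:nu} gives $\kappa=\log_3\alpha-\log_3\log_3\alpha+O(1)$.

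Three things have to be proved. The computed eigenvalues must form an interval, whatever coincidences occur among the shifts. The two ends of this interval compete for the algorithm, and must not disturb each other. Finally, the density of charges must settle at the fixed point.

\subsection{Estimates from random matrix theory}\label{s:rmt}

Let $\rho$ be the limiting density of eigenvalues. It is supported on an interval $[E_-,E_+]$, where it is a positive smooth multiple of $\sqrt{(E_+-\lambda)(\lambda-E_-)}$. We call the numbers $x_j=N\lambda_j$ \emph{sites}. Let $w_j$ be the squared modulus of the first component of the $j$th unit eigenvector, and put
\[
\varrho(x)=\rho(x/N),\quad g_j=\varrho(x_j)(x_{j+1}-x_j),\quad \ell=\log N,\quad \gamma=10^{-3},\quad \vp=\exp(\ell^\gamma).
\]
Thus $\vp=N^{o(1)}$ exceeds every power of $\ell$. The letters $c$ and $C$ denote small and large positive constants. The following conditions refer to a sequence of matrices with $N\to\infty$.

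\begin{condition}\label{c:eig}
\begin{enumerate}
\item The number of sites in any interval differs from the integral of $\varrho$ over it by at most $\vp$. Also $|x_1-NE_-|+|x_N-NE_+|\le N^{1/3}\vp$.
\item For each fixed $k\ge1$, $\min_j(x_{j+k}-x_j)\ge N^{-1/k-o(1)}$.
\item $\sum_j(x_{j+1}-x_j)^{-1/2}\le CN$.
\end{enumerate}
\end{condition}

\begin{condition}\label{c:vec}
Call $x_j$ \emph{heavy} if $w_j\ge1/(N\vp)$.
\begin{enumerate}
\item $N^{-C}\le w_j\le\vp/N$ for all $j$, and $\sum_jw_j\delta_{\lambda_j}\to\rho$ weakly.
\item All but $N/\ell$ sites are heavy. For each compact $K\subset(E_-,E_+)$ and large $N$, every interval of length $\vp$ in $NK$ contains a heavy site.
\end{enumerate}
\end{condition}

\begin{condition}\label{c:loc}
If $0<p<p'<1$ and $j$ is a uniformly random index in $[pN,p'N]$, then $(g_{j+i})_{i\in\mathbb Z}$ converges in distribution to the gap sequence of $\mathrm{Sine}_\beta$.
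\end{condition}

We use two facts about $\mathrm{Sine}_\beta$, $\beta=1,2$. First, its gap sequence is reversible and ergodic, with $\mathbb Eg_0=1$ and $\mathbb P(g_0\le t)\le Ct$. This follows from the classical formulas for the correlation functions, which are bounded and factorize at large distances. Second, given the configuration outside a bounded interval, the number of points inside is determined, and their law is equivalent to Lebesgue measure \cite[Theorem 1.1]{DHLM}. In particular, finitely many gaps have a joint density. Also,
\begin{equation}\label{e:tol}
\text{there is no finite measurable function $Z$ such that } g_0\le Z(g_{-1},g_{-2},\dots)\ \text{a.s.}
\end{equation}
Indeed, otherwise there would be $G>0$ and an event of positive probability, determined by the negative points, which forces a point in $[0,G]$. This contradicts the second fact for the interval $[0,2G]$.

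\begin{theorem}\label{t:rmt}
For WEs and IEs, Conditions~\ref{c:eig}--\ref{c:loc} hold in probability. That is, the limits hold in probability, and each inequality holds with probability at least $1-\eta-o(1)$ if $C=C(\eta)$ is large.
\end{theorem}

\begin{proof}
In both cases the rescaled bulk correlation functions, averaged over any fixed interval of energies, converge to those of $\mathrm{Sine}_\beta$ \cite{EY,DKMVZ}. This gives Condition~\ref{c:loc} after averaging over $H$. Any limit of the empirical law of $(g_{j+i})_i$ is then a random stationary law whose mean is ergodic. Ergodic laws are extreme points, so this limit is deterministic.

For an IE, the counting function deviates from its limit by $O(\ell)$, and the extreme sites by $O(N^{1/3}\ell)$, with probability tending to one \cite[Theorems 1.2 and 1.3]{CFLW}. The eigenvalues are determinantal with one-point density at most $CN$ \cite{DKMVZ}. By Hadamard's inequality, the expected number of $j$ with $x_{j+k}-x_j\le t$ is at most $C_kNt^k$. This gives Condition~\ref{c:eig}. The $w_j$ are normalized iid exponential variables, independent of the eigenvalues, and this gives Condition~\ref{c:vec}.

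For a WE put $\psi=\vp^{1/100}$. By the local law and rigidity \cite[Theorems 2.1 and 2.2]{EYY}, the following hold with probability tending to one. Condition~\ref{c:eig}.1 is true with $\psi$ in place of $\vp$. All squared eigenvector components are at most $\psi/N$. The entry $(H-z)^{-1}_{11}$ is within $o(1)$ of the Stieltjes transform of $\rho$ for bounded $z$ with $\operatorname{Im}z\ge\psi/N$. In particular, for $x$ in the bulk,
\[
\sum_j\frac{Nw_j\psi}{(x_j-x)^2+\psi^2}\ge c .
\]
The sites farther than $\vp/2$ from $x$ contribute $o(1)$, and so do the nearer sites that are not heavy. Hence there is a heavy site within $\vp/2$ of $x$.

By \cite[Corollaries 2.2 and 2.5]{NTV}, $\mathbb P(x_{j+k}-x_j\le t)\le C_kt^k$ for $N^{-2}\le t\le1$, uniformly in $j$. This gives the rest of Condition~\ref{c:eig}. By \cite[Theorem 3.3]{NTV}, $\min_jw_j\ge N^{-C}$ with probability tending to one.

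It remains to count the heavy sites. Let $y_k/N$ and $v_k$ be the eigenvalues and unit eigenvectors of the minor of $H$ without the first row and column. Let $h=(H_{i1})_{i\ge2}$ and $\xi_k=N\langle v_k,h\rangle^2$. Then
\[
\lambda_j-H_{11}=\sum_k\frac{\xi_k}{x_j-y_k},\qquad \frac1{w_j}=1+N\sum_k\frac{\xi_k}{(x_j-y_k)^2}.
\]
The preceding estimates apply to the minor. With probability tending to one, all $\xi_k\le\psi$, and at most $N/(2\ell)$ indices $k$ have $\xi_k<1/\psi$ or $|y_k-y_{k\pm1}|<1/\psi$. Here we use the Berry--Esseen theorem for $\xi_k$. Suppose that the $y_k$ nearest to $x_j$ is not one of these. The other terms of the first sum then add up to at most $\psi^4$ in absolute value. So $|x_j-y_k|\ge\psi^{-6}$, and $1/w_j\le N\psi^{15}$. By interlacing, each $y_k$ is nearest to at most two sites.
\end{proof}

\subsection{Technical lemmas}\label{s:tech}

From now on we multiply $J$ by $N$. Its eigenvalues are the sites, and the tolerance is $\he=N\epsilon\le N^{-3-c}$.

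Let $\mu=\sum_i\mu_i\delta_{x_i}$ be the spectral measure of $(J,e_1)$. It has mean $a_1$ and variance $b_1^2$. The eigenvalues $s,s'$ of the leading $2\times2$ block are the \emph{nodes} of the two-point Gauss rule for $\mu$, which is exact on cubic polynomials. Since $(s-a_1)(s'-a_1)=-b_1^2$, the shift is a node with $|s-a_1|\le b_1$. Its weight $\omega$ in the Gauss rule is at least $1/2$. Heine's formula reads
\begin{equation}\label{e:heine}
b_1^2(x-s)(x-s')=\sum_{i<k}\mu_i\mu_k(x_i-x_k)^2(x-x_i)(x-x_k).
\end{equation}
Every statement below has a mirror image under $x\mapsto-x$, which we use without comment.

\begin{lemma}\label{l:third}
For every $y$, $\ s\le y+3\big(\int(x-y)_+^3\,\D\mu\big)^{1/3}$.
\end{lemma}

\begin{proof}
Take $y=0$, assume $s>0$, and put $S=(\int x_+^3\D\mu)^{1/3}$. If $s'\ge0$ then $s/2\le a_1\le S$. If $s'<0$, apply the Gauss rule to $x(x-s')^2/(s-s')^2$. This function is at most $x_++x_+^3/s^2$. Hence $s/2\le S+S^3/s^2$, which forces $S\ge s/3$.
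\end{proof}

\begin{lemma}\label{l:two}
Let $\mu$ be supported in $[-CN,CN]$. Suppose that all but $C\E^{-\vp}$ of its mass lies in two intervals $I_\pm$, of lengths $D_\pm\in[1,2N^{0.4}]$, at distance at least $N^{0.9}$ from each other. Then for one of the two signs, say $+$, we have $\mu(I_+)\ge1/4$ and $\operatorname{dist}(s,I_+)\le CD_+$. If also $\mu(I_-)\ge N^{-1/2}$, then $s$ is within $N^{-0.09}$ of the barycenter of $\mu|_{I_+}$.
\end{lemma}

\begin{proof}
The exceptional mass changes the quantities below by $N^C\E^{-\vp}$, and we ignore it. Put $p_\pm=\mu(I_\pm)$. Suppose that $p_+\ge1/3$, and place the barycenters of $I_+$ and $I_-$ at $0$ and $-L$. If $p_-L^2\le D_+^2$, then $|s|\le|a_1|+b_1\le CD_+$, and $p_-<N^{-1/2}$.

Otherwise divide \eqref{e:heine} by $p_+p_-L^3$ and take $|x|\le1$. The pairs with one point in each interval give $(1+o(1))x+O(D_+^2/L)$. The pairs in $I_+$ give $O(D_+^4/(p_-L^3))=O(D_+^2/L)$. The pairs in $I_-$ give $O(D_-^2/L)$. So there is a node within $CN^{-0.1}$ of $0$. If $p_+\ge2/3$, this node is the shift, because $|a_1|=p_-L\le b_1/\sqrt2$ and $b_1\ge c$. If $p_+,p_-\ge1/3$, there is one node at each barycenter. The case $p_-\ge2/3$ is symmetric.
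\end{proof}

\section{Estimates for the QR algorithm}\label{s:qr}

In this section we fix a sequence of matrices satisfying Conditions~\ref{c:eig} and~\ref{c:vec}, and take $N$ large. The last step of a stage is called \emph{final}. The shifts of the other steps are called \emph{charges}. A site is \emph{active} at a step if no earlier deflation has removed it. We write $n_j$ for the length of the stage that removes $x_j$, and call this stage $j$. For the site that remains at the end we put $n_j=0$.

\subsection{A single stage}

Consider one step. Let $J^+$ be $J'$ without its first row and column, and let $\mu'$ and $\mu^+$ be the spectral measures of $J'$ and $J^+$. Choose signs so that $\tau=\mathsf L_{11}\ge0$ and $v=\mathsf Q^Te_1=\chi e_1+\sigma e_2$ with $\sigma>0$. Since $J'-s=\mathsf Q^T\mathsf L^T$,
\begin{equation}\label{e:step}
(J'-s)e_1=\tau v,\qquad (J'-s)v=\tau e_1+\sigma(J^+-s+\tau\chi)e_2 .
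\end{equation}
The spectral measure of $(J',v)$ is $\mu$. It follows that
\begin{equation}\label{e:step2}
\D\mu'=\frac{\tau^2\,\D\mu}{(x-s)^2},\qquad b_1'=\tau\sigma,\qquad |a_1'-s|\le\tau,\qquad \sigma b_2'\le b_1\le CN\sigma .
\end{equation}
For the last two inequalities use $b_1=\min_a\|(J'-a)v\|$: take the third component for the lower bound, and $a=a_1'$ for the upper bound. If $s$ is an eigenvalue, then $\tau=0$, and all formulas are understood by continuity in $s$.

The next lemma is essentially the convergence theorem of \cite{HP}.

\begin{lemma}\label{l:hp}
Index the steps of a stage by $k$, and let $x_*$ be the eigenvalue nearest to the value recorded at its end. Then $\tau\le\sqrt2\,b_1$ at each step, and
\[
\tau_{k+i}\le C2^{-i/6}\tau_k,\qquad |s_k-x_*|\le C\tau_k .
\]
A charge has $\tau>\he$, and a final step has $\tau\le N^{-1-c}$. A stage has at most $C\ell$ steps.
\end{lemma}

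\begin{proof}
For any vector $z$ we have $\langle(J-s)^{-1}e_1,(J-s)z\rangle=z_1$, and $\|(J-s)^{-1}e_1\|=1/\tau$. Take $z=e_1$, and then take the unit eigenvector of the $2\times2$ block that belongs to $s$. The two vectors $(J-s)z$ are orthogonal, so
\[
\tau^{-2}\ge(2b_1^2)^{-1}+b_2^{-2}\ge\sqrt2/(b_1b_2).
\]
Put $\Xi=b_1^2b_2$. Then $\tau^3\le2\Xi$, and \eqref{e:step2} gives $\Xi'\le\tau^2b_1\le\Xi/\sqrt2$. It also gives $\Xi_{k+2}\le2\tau_k^3$. This proves the decay of $\tau$. Next, $|s_{k+1}-s_k|\le|a_1'-s_k|+b_1'\le2\tau_k$, and likewise $|x_*-s|\le2\tau$ at the final step. A charge has $\tau\ge b_1'>\he$. A final step has $\tau^2\le\sqrt2\,\tau b_1\le CNb_1'\le CN\he$.
\end{proof}

Convergence is much faster across scales at which there is no spectrum.

\begin{lemma}\label{l:length}
Suppose that at every step of a stage $\mu$ has mass at most $N^{-10\alpha}$ outside a set $\mathcal Z$. Suppose that $\mathcal Z$ meets at most $A\ge1$ of the shells $2^p\le|x-x_*|<2^{p+1}$, $p\in\mathbb Z$. Then the stage has at most $CA\log(2+\ell/A)$ steps.
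\end{lemma}

\begin{proof}
Let $V_k^2=\int(x-x_*)^2\D\mu$ at step $k$. By Lemma~\ref{l:hp}, $\tau_k\le\sqrt2V_k$ and $V_{k+1}\le C\tau_k$. Hence $V_{k+i}\le C2^{-i/6}V_k$, and $V$ crosses each shell in $O(1)$ steps. Suppose that $\mathcal Z$ misses the region $d<|x-x_*|<d'$, and that $V_k\le cd'$. The points beyond $d'$ satisfy $|x-s_k|\ge|x-x_*|/2$ and have mass at most $(V_k/d')^2$. So \eqref{e:step2} gives
\begin{equation}\label{e:quad}
V_{k+1}\le d+3V_k^2/d'+N^{-4\alpha}.
\end{equation}
Thus $V$ crosses a run of $p$ empty shells in $C\log(2+p)$ steps. At every step but the first we have $\he<V\le CN$, so there are $O(\ell)$ shells to cross. The bound follows from the concavity of the logarithm.
\end{proof}

Define the \emph{mass} $m$ as follows. It starts at $1$, is multiplied by $\tau^{-2}$ at each charge, and is multiplied by $\sigma^2$ at each final step. The \emph{weight} of an active site is $u_j=m\mu_j$. A charge $s$ divides $u_j$ by $(x_j-s)^2$. Define the \emph{potential}
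\[
\Phi(x)=-\sum_s\log\max(|x-s|,N^{-2}),
\]
where the sum is over the charges placed so far.

\begin{lemma}\label{l:weights}
Over the whole run, the deflations move an active eigenvalue by at most $N^{-4}$. Any collection of final steps that it survives multiplies its weight by $1+O(N^{-c})$ in total. Consequently
\begin{equation}\label{e:weights}
u_j\ge(1-o(1))\,w_j\E^{2\Phi(x_j)},
\end{equation}
with asymptotic equality if $x_j$ is at distance at least $N^{-2}$ from all the charges.
\end{lemma}

\begin{proof}
Consider a final step. By induction the smallest gap is $\underline g\ge N^{-1-o(1)}$. Put $\iota=b_1'/\underline g\le N^{-2}$ and $d_i=x_i-x_*$, so that $\sum_i\mu_i'd_i^2\le2b_1'^2$. By Weyl's inequality, each $x_j\ne x_*$ is within $b_1'$ of an eigenvalue $z$ of $J^+$. Let $G$ and $G^+$ be the Stieltjes transforms of $\mu'$ and $\mu^+$. The identity $-1/G(\zeta)=\zeta-a_1'+b_1'^2G^+(\zeta)$ gives $G(z)=0$ and $b_1'^2\mu^+(\{z\})=1/G'(z)$.

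For every other site, $\max(|d_i|,|x_i-x_j|)\ge|d_j|/2$. So the sites other than $x_j$ and $x_*$ contribute $O(\iota^2/|d_j|)$ to $G(z)$ and $O(\iota^2/d_j^2)$ to $G'(z)$. Therefore
\[
x_j-z=(1+O(\iota))\,\mu_j'd_j,\qquad b_1'^2\mu^+(\{z\})=(1+O(\iota))\,\mu_j'd_j^2 .
\]
The displacement is at most $C\he^2/\underline g\le N^{-5}$. The weight is multiplied by
\[
(1+O(\iota))\,\frac{d_j^2}{(x_j-s)^2}=1+O\big(\iota+N^{-1-c}/|d_j|\big).
\]
The sum of $1/|d_j|$ over all stages is at most $C\ell/\underline g$. This proves the first two claims. The last one follows because there are at most $CN\ell$ charges.
\end{proof}

We identify each active eigenvalue with its site; distances to the current shift always refer to its current position. A stage with one step leaves no charge. The next lemma shows that such stages cannot predominate. The reason is that removing an atom located at a node does not move the nodes.

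\begin{lemma}\label{l:lucky}
There is a constant $K_0$ such that any $K_0$ consecutive one-step stages divide the mass by at least $N$. Consequently the first $k$ steps contain at least $ck-C$ charges.
\end{lemma}

\begin{proof}
By increasing $K_0$ we may disregard the last few stages of the run. A final step multiplies $m^2b_1^2$ by $\vartheta=\sigma^4B^2/b_1^2$, where $B=b_2'$. By \eqref{e:step2}, $\vartheta\le\sigma^2\le1$. We claim that, for a small constant $\delta$, three consecutive one-step stages cannot all have $\vartheta\ge N^{-\delta}$.

Suppose that they do. In each of them $\eta:=\tau/\sigma^2\le\he N^{2\delta}$. Consider the first or the second, and take $s=0$. Let $M_k$ and $M_k^+$ be the moments of $\mu$ and $\mu^+$, and put $R^2=M_2^+$. We have $\eta\le R$, since otherwise, by Lemma~\ref{l:hp}, this stage and the next would remove sites within $C\eta$ of each other. Now \eqref{e:step} gives
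\[
M_k/\sigma^2=M_k^++O(\eta R^{k-1}),\qquad k=1,2,3,
\]
and also $2b_1^2\ge M_2\ge\sigma^2(R-\tau)^2$. Thus $N^{-\delta}b_1\le B\le R\le3N^\delta b_1$. Moreover $|s'|\ge2b_1$.

The polynomial $x(x-s')$ is orthogonal to $1$ and $x$ for $\mu$. Hence
\[
\int x^i\cdot x(x-s')\,\D\mu^+=O(\eta N^\delta R^i|s'|),\qquad i=0,1.
\]
At a node $y$ of $\mu^+$, this polynomial equals its projection in $L^2(\mu^+)$ onto the linear polynomials. Since $\max(|y|,|y-s'|)\ge|s'|/2$, we obtain
\[
\operatorname{dist}(y,\{s,s'\})\le\eta N^{C\delta}\big(1+|y-M_1^+|/B\big).
\]
So the second shift is within $\he N^{C\delta}$ of a node of the first measure, and the third shift is within $\he N^{C\delta}$ of a node $y$ of the second measure. In the notation of the second stage, $|y-a_1|\le N^{C\delta}R\le N^{C\delta}b_1$. Hence $y$, too, is within $\he N^{C\delta}$ of a node of the first measure. That measure has only two nodes, so two of the three removed sites are within $\he N^{C\delta}$ of each other. This contradicts Condition~\ref{c:eig}.2, and the claim follows.

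Suppose now that $K_0$ consecutive one-step stages divide $m$ by less than $N$. If $K_0$ is large, the claim gives $b_1^2\le N^{-10}$ before the last of them. The site removed by that stage is within $Cb_1$ of $a_1$. By Chebyshev's inequality it carries all but a fraction $N^{-7}$ of the mass. By Lemma~\ref{l:weights}, its removal divides the mass by more than $N$, a contradiction.

For the last assertion, suppose that $Q$ charges have been placed. Each multiplies $m$ by at most $\he^{-2}$, final steps never increase $m$, and $m\ge N^{-C(1+Q)}$ by \eqref{e:weights}. So there are at most $C(1+Q)$ disjoint runs of $K_0$ one-step stages, and hence at most $C(1+Q)$ stages.
\end{proof}

Since $w_j\le\vp/N$, fewer than $K_0$ stages precede the first charge. We discard these stages and their sites, and count steps from the first charge $s_0$. This affects the conditions only by constant factors. By Condition~\ref{c:vec}.1, $s_0/N$ is within $o(1)$ of a node of $\rho$. It therefore stays away from $E_\pm$ and from the mean of $\rho$.

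\subsection{The computed eigenvalues form an interval}

The \emph{hull} $[z_-,z_+]$ is the interval spanned by the shifts used so far, and $L$ is its length. All sites at distance more than $1$ from the hull are active. For $y\ge s_0$ let $t(y)$ be the first step whose shift exceeds $y$. For $z$ to the right of the hull define the \emph{field}
\[
F_t(z)=\sum_s\frac1{z-s},
\]
summed over the charges placed before step $t$.

Call $y$ \emph{generic} if it is at distance at least $3N^{-2}$ from every shift of the run. The other points form a set of measure $O(\ell/N)$. If $y$ is generic, Lemma~\ref{l:third} shows that $\mu((y+N^{-2},\infty))\ge cN^{-9}$ at step $t(y)$. The potential decreases to the right of the hull, so
\begin{equation}\label{e:passage}
m\le CN^9\E^{2\Phi(y)}\qquad\text{at step }t(y).
\end{equation}
The next lemma is our main tool. It says that the hull can leave an active site behind only by laying down many charges.

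\begin{lemma}\label{l:behind}
Let $2\le Y^{1/2}\le Y_0\le Y/2$. Let $x$ be a site with $x+Y_0\ge s_0$ that is active at step $t(x+Y)$. Let $Q$ be the number of charges placed in $(x,x+Y]$ before that step. Let $h(y)=\sum_s(x+y-s)^{-1}$, summed over the charges $s\le x$ placed before $t(x+y)$. Then
\[
\int_{Y_0}^Y\min(h(y),\ell)\,\frac{\D y}y\le C\Big(\frac QY+\frac\ell{Y_0}\Big).
\]
\end{lemma}

\begin{proof}
Take $x=0$. For generic $y\in[Y_0,Y]$, \eqref{e:weights} and \eqref{e:passage} give $\Phi(0)-\Phi(y)\le C\ell$ at step $t(y)$. A charge $s\le0$ contributes at least $y/(2(y-s))$ to the left side, and a charge in $(0,1]$ contributes a nonnegative amount. Thus
\[
\tfrac12\,y\min(h(y),\ell)\le C\ell+\sum_z\log\frac z{y-z},
\]
where $z$ runs over the charges in $(1,y]$ placed before $t(y)$. Integrate this against
\[
y^{-2}\,\mathbf 1_{[Y_0,Y]}\,\D y+8Y^{-2}\,\mathbf 1_{[Y/2,Y]}\,\D y .
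\]
The non-generic $y$ cause an error $o(Q/Y+\ell/Y_0)$. It suffices to show that each $z$ contributes at most $C/Y$.

A given $z$ is counted for $y$ in an interval $[y_0,Y]$ with $y_0\ge z$. Now
\[
\int_z^\infty\log\frac z{y-z}\,\frac{\D y}{y^2}=0,
\]
and the integrand is first positive and then negative. So the integral over $[y_0,\infty)$ is nonpositive, and the first measure contributes at most
\[
\int_Y^\infty\log\frac yz\,\frac{\D y}{y^2}=\frac{1+\log(Y/z)}Y .
\]
If $z\ge Y/4$, the second measure contributes at most $8/Y$. If $z<Y/4$ and $y_0\le Y/2$, it contributes at most $-4Y^{-1}\log(Y/4z)$. If $z<Y/4$ and $y_0>Y/2$, the integrand is negative on $[y_0,Y]$. In each case the total is at most $C/Y$.
\end{proof}

We record the case $Y_0=Y^{0.9}$. Let $s_0<x<x'<x''$, and let the site $x$ be active at step $t(x')$. Suppose that $Y=x'-x\ge\vp$ and $F=F_{t(x)}(x')\ge Y^{-0.8}$. Then
\begin{equation}\label{e:chain}
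Q\ge c\min(F,\ell)\,Y\log Y,\qquad F_{t(x')}(x'')\ge\frac Q{x''-x}.
\end{equation}
So the field is amplified along any chain of sites that are left behind. From now on put
\[
k_0=\vp^{20},\qquad W=\vp^{100}.
\]

\begin{lemma}\label{l:start}
After $k$ steps, $L\le\vp^{90}+\ell^3k$.
\end{lemma}

\begin{proof}
We first show that $L\le C\vp^{86}$ for $k\le k_0$. Put $r=\vp^{22}$. During these steps every interval of length $r/2$ near $s_0$ contains an active heavy site.

Suppose that $s_0$ is the only charge so far, and put $M_i=\sum_ju_j(x_j-s_0)^i$. A heavy site near $s_0$ gives $M_0\ge1/(Nr^3)$. The sites farther than $r$ from $s_0$ contribute $O(\vp\ell/N)$ to $M_1$, at most $2$ to $M_2$, and a quantity of exact order $N$ to $M_3$. In particular $|M_1|\le Cr^3M_0$. If $M_0\ge r^{-2}$, then $M_2\le3r^2M_0$, and $|s-s_0|\le Cr$. Otherwise $M_2\le3$ and $cN\le|M_3|\le CN$. The nodes, measured from $s_0$, solve
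\[
(M_0M_2-M_1^2)y^2-(M_0M_3-M_1M_2)y+(M_1M_3-M_2^2)=0 .
\]
The smaller root has modulus at most $2|M_1M_3-M_2^2|/|M_0M_3-M_1M_2|\le Cr^3$. The shift is the root nearest to $M_1/M_0$, so again $|s-s_0|\le Cr^3$.

Suppose next that the rightmost charge $z$ has another charge within $Cr^3$ of it. Compare a site $z+y$, $y>r$, with an active heavy site in $[z+1,z+r]$. Its $\mu$-mass is at most $C\vp^2(r/y)^2(r^3/y)^2$. Hence $\int(x-z-r)_+^3\D\mu\le C\vp^2\ell r^8$, and Lemma~\ref{l:third} gives $s\le z+r^3$. The supposition therefore persists, and $L\le Ck_0r^3=C\vp^{86}$.

Now suppose that step $k$ is the first after which $L>\Lambda:=\vp^{90}+\ell^3k$. Then, say, $z_+\ge s_0+\Lambda/2$, and $\varrho\ge c$ on $[s_0+\Lambda/4,s_0+3\Lambda/8]$. Cut this interval into $\lfloor\ell^2\rfloor$ equal pieces, of length $Y\ge\max(\vp^{89},\ell k/8)$. Each piece contains more than $k$ sites. Choose a site active at step $k$ in every second piece, and call these sites $y_1<y_2<\cdots$.

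The step $k'=t(y_1)$ satisfies $k'>k_0$ and $\Lambda/4\le\vp^{90}+\ell^3k'$. By Lemma~\ref{l:lucky},
\[
F_{t(y_1)}(y_2)\ge ck'/\Lambda\ge c\vp^{-70}\ge Y^{-0.8}.
\]
By \eqref{e:chain}, the numbers $F_{t(y_i)}(y_{i+1})$ at least double until they exceed $1$. This happens for some $i\le\ell$. Then \eqref{e:chain} gives more than $k$ charges, a contradiction.
\end{proof}

Let $\mathcal B_p$ be the part of $[NE_-,NE_+]$ at distance at least $N\ell^{-p}$ from both endpoints. We have $\varrho\ge c\ell^{-p/2}$ on $\mathcal B_p$, and $\varrho\le C\ell^{-p/2}$ outside it. Put $\zeta(y)=W$ for $y\in\mathcal B_9$, and $\zeta(y)=N^{0.4}$ otherwise.

After step $k_0$, Lemmas~\ref{l:lucky} and~\ref{l:start} show that the number of charges is at least $c\max(k_0,\vp^{-70}L)$. With $\zeta=\zeta(z_+)$, the potential therefore drops by at least $c\vp^{20}$ between $z_++\zeta/2$ and $z_++\zeta$. The first site beyond $z_++1$, if there is one, lies before $z_++\zeta/2$. Hence
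\begin{equation}\label{e:local}
\mu\big((z_++\zeta,\infty)\big)\le\E^{-\vp}\,\mu\big((z_+,z_++\zeta]\big).
\end{equation}

To count charges we use the following observation. Suppose that $Y\ge1$, that a shift lies in $[y-Y,y]$, and that $\mu((y+Y,\infty))\le N^{-4}$ at that step. Lemma~\ref{l:third} gives $\mu([y-2Y,y+Y])\ge c$, so $\tau\le CY$. By Lemma~\ref{l:hp} the stage removes a site within $CY$ of $y$. Thus
\begin{equation}\label{e:count}
\text{the number of such shifts is at most}\ \sum_{|x_j-y|\le CY}n_j .
\end{equation}
If $Y\ge\zeta(y)$, then by \eqref{e:local} this covers all the shifts in $[y-Y,y]$ after step $k_0$ and before $t(y)$. The stages that begin during the first $k_0$ steps use at most $2k_0$ steps in all, and we call them \emph{early}.

\begin{lemma}\label{l:sparse}
Whenever $L\ge W^2$, there are at least $cL$ charges. Moreover $n_j=o(\ell)$, uniformly over the stages that are not early and have $x_j\in\mathcal B_7$.
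\end{lemma}

\begin{proof}
Let $Y\ge W$. Let $s_0<y_0<y_1<\dots<y_K$ be sites in $\mathcal B_8$, all active at step $t(y_K)$, with spacings in $[Y,Y\ell^{\gamma/2}]$. We claim that $K\le C$. By Lemmas~\ref{l:lucky} and~\ref{l:start}, there are at least $cL/\ell^3$ charges once $L\ge W$. So $F_{t(y_1)}(y_2)\ge\ell^{-4}$. By \eqref{e:chain}, the numbers $F_{t(y_i)}(y_{i+1})$ grow by a factor $c\ell^{\gamma/2}$ until they exceed $\ell$. If they did exceed $\ell$, then \eqref{e:chain} would give at least $c\ell^{1+\gamma}(y_{i+1}-y_i)$ charges in $(y_i,y_{i+1}]$. This contradicts \eqref{e:count} and $n_j\le C\ell$. The claim follows.

If $L\ge W^2$ and, say, $z_+\ge s_0+L/2$, cut $[s_0+L/4,s_0+3L/8]$ into a large fixed number of pieces. By the claim, one of them has no active site. So there have been at least $cL$ steps, and hence $cL$ charges.

For the second statement apply Lemma~\ref{l:length}. Let $\mathcal Z$ consist of the sites active during stage $j$ that lie in $[z_--\zeta(z_-),z_++\zeta(z_+)]$, the hull being taken at the end of the stage. We count the shells that meet $\mathcal Z$.

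Those of radius less than $1$ number $o(\ell)$, by Condition~\ref{c:eig}.2. There are $O(\ell^\gamma)$ shells with radius between $1$ and $W$ or between $N\ell^{-7}/4$ and $CN$. Among the remaining shells, the part of $\mathcal Z$ outside the hull meets $O(1)$. By the claim, the part inside meets $O(1)$ shells in each range of radii $[Y,Y\ell^{\gamma/2}/4]$, and hence $O(\ell/\log\ell)$ in all. Thus $A=o(\ell)$.
\end{proof}

\begin{proposition}\label{p:interval}
Fix a small $\delta>0$. At every step, each active site in the hull is within $N^{0.4}$ of an endpoint of the hull. If the site lies in $\mathcal B_6$, it is within $N^\delta$ of an endpoint.
\end{proposition}

\begin{proof}
Suppose that the active site $x\ge s_0$ violates the statement. There are three cases.

If $x\notin\mathcal B_6$, take $Y=N^{0.4}$. Lemma~\ref{l:sparse} gives $F_{t(x)}(x+Y)\ge c$, so \eqref{e:chain} gives $cY\ell$ charges in $(x,x+Y]$. But $\varrho\le C\ell^{-3}$ near $x$, so \eqref{e:count} allows only $CY\ell^{-2}$.

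If $x\in\mathcal B_6$ and $x-s_0\ge N^{\delta/2}$, take $Y=N^{\delta/2}$. Again there are $cY\ell$ charges, while \eqref{e:count} and Lemma~\ref{l:sparse} allow only $o(Y\ell)$.

If $x-s_0<N^{\delta/2}$, take $Y=N^\delta$ and $Y_0=Y^{0.9}$. For $y\in[Y_0,Y]$, consider the first step whose shift leaves $[x-y,x+y]$. By Lemma~\ref{l:sparse}, at least $cy$ charges lie in this interval by then. So the function $h$ of Lemma~\ref{l:behind} and its mirror image have sum at least $c$. Adding that lemma to its mirror image gives $cY\ell$ charges, and we reach the same contradiction.
\end{proof}

\subsection{The field at the ends of the interval}

Once $L\ge2N^{0.9}$, Proposition~\ref{p:interval} and \eqref{e:local} show that Lemma~\ref{l:two} applies at every step, with intervals $I_\pm$ around $z_\pm$. If $z_+\in\mathcal B_6$, then $I_+$ has length at most $2N^\delta$. Each step is therefore a \emph{right} or a \emph{left} step. It has $\tau\le CN^{0.4}$, so all the steps of a stage are on the same side. Let $m_\pm$ be the total weights to the right and left of the midpoint of the hull. At a right step $m_+\ge m/4$.

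\begin{proposition}\label{p:field}
If $y\in\mathcal B_5$ and $y\ge s_0+3N^{0.9}$, then $F_{t(y)}(y+N^{0.6})\ge c\varrho(y)\ell$.
\end{proposition}

\begin{proof}
Let $r\in[N^{0.6},N^{0.7}]$, with $y-r$ generic. Let $Q_r$ be the number of charges placed in $[y-2r,y]$ before $t(y)$, and put $F^{(r)}=F_{t(y)}(y+r)$. We follow
\[
\Psi=\log m_+-2\Phi(y+r)
\]
from step $t(y-r)$ to step $t(y)$. Initially $\Psi\le C(\ell+\ell Q_r+rF^{(r)})$, by \eqref{e:passage}. At the end $\Psi\ge-C\ell$, because there is an active site in $(y+1,y+r)$. A right charge raises $\Psi$ by at most $C\ell$, since $m_+\ge m/4$ and $\tau>\he$. A left charge $s$ raises it by at most $Cr/(y+r-s)$. By Lemma~\ref{l:weights}, the final steps raise it by $O(rN^{-c})$ in all. Hence the total decrease of $\Psi$ in the right stages is at most
\begin{equation}\label{e:budget}
C\big(\ell+\ell Q_r+rF^{(r)}+rN^{-c}\big).
\end{equation}

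By Proposition~\ref{p:interval} this period contains at least $c\varrho(y)r$ right stages. Group them into blocks of $K$ successive right stages, with $K$ a large constant. Discard the blocks that contain a right charge, and those during which $N^{1/2}$ or more left charges are placed. At most $Q_r+C\ell N^{1/2}$ blocks are discarded. We claim that the right stages of each remaining block together divide $m_+$ by at least $N^{0.02}$.

Suppose not. By Lemma~\ref{l:lucky}, no $K_0$ of these stages are consecutive in time. So each of them, except for the last $K_0$, is followed by a left stage within the block. At that left stage $m_-\ge m_+/4$. Hence $m_-\ge cN^{-0.02}m_+$ at the right stage in question. By Lemma~\ref{l:two}, the site that this stage removes is within $2N^{-0.09}$ of the barycenter of $\mu|_{I_+}$.

Its removal then moves the barycenter by $O(N^{-0.07})$. The final steps and the left charges change the ratios of the weights in $I_+$ by factors $1+O(N^{-c})$, and so move the barycenter by $O(N^{\delta-c})$. Take $\delta<c/2$. We have found $K-K_0$ sites in an interval of length $N^{-c'}$, where $c'>0$ does not depend on $K$. For large $K$ this contradicts Condition~\ref{c:eig}.2, and the claim follows.

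Comparing with \eqref{e:budget}, we get
\[
Q_r/r+F^{(r)}/\ell\ge c\varrho(y).
\]
If $F^{(r)}\ge c\varrho(y)\ell/2$ for some $r$, we are done. Otherwise $Q_r/r\ge c\varrho(y)/2$ for $c\ell$ values of $r$ with successive ratios at least $2$. The sum of $Q_r/r$ over these values is at most $CF_{t(y)}(y+N^{0.6})$.
\end{proof}

\begin{corollary}\label{c:narrow}
A site $x\in\mathcal B_5$ with $x\ge s_0+3N^{0.9}$ is removed before step $t(x+W)$. If $x_j\in\mathcal B_4$ and $|x_j-s_0|\ge N\ell^{-3}$, then the shifts of stage $j$ lie within $CW$ of $x_j$, and
\[
n_j\le C\Big(\ell^\gamma+\max_\pm\log^+\frac1{|x_j-x_{j\pm1}|}\Big)\log\ell .
\]
\end{corollary}

\begin{proof}
If $x$ were active at step $t(x+W)$, then Lemma~\ref{l:behind}, with $Y=2Y_0=W$, would give $c\varrho(x)\ell W$ charges. But \eqref{e:count} and Lemma~\ref{l:sparse} allow only $o(\ell)\varrho(x)W$. So during stage $j$ the interval $I_\pm$ containing $x_j$ may be taken of length $CW$. The other interval meets $O(1)$ shells around $x_j$. Now apply Lemmas~\ref{l:two} and~\ref{l:length}.
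\end{proof}

\subsection{Good sites}

Call $j$ \emph{regular} if $x_j\in\mathcal B_3$, $|x_j-s_0|\ge N\ell^{-2}$, and no gap within distance $W^2$ of $x_j$ is shorter than $W^{-6}$. By Condition~\ref{c:eig}, all but $CN\ell^{-2}$ indices are regular. By Corollary~\ref{c:narrow}, $n_i\le\ell^{2\gamma}$ for every site $x_i$ within $W^2/2$ of a regular site.

For $x_i\in\mathcal B_4$ put
\[
\pi_i=g_i+g_i^{-1/4}+\ell\cdot\mathbf 1\{x_i\text{ is not heavy}\},
\]
and put $\pi_i=0$ otherwise. Then $\sum_i\pi_i\le CN$; for the second term use Condition~\ref{c:eig}.3 and the Cauchy--Schwarz inequality. Call a regular $j$ \emph{good} if the average of $\pi$ over every interval of indices containing $j$ is at most $\ell^{0.01}$. By the Hardy--Littlewood maximal inequality, at most $CN\ell^{-0.01}$ regular indices are not good. Hence
\begin{equation}\label{e:bad}
\sum_{j\text{ not good}}n_j\le CN\ell^{-2}\cdot\ell+CN\ell^{-0.01}\ell^{2\gamma}=o(N).
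\end{equation}

Let $j$ be good, with $x_j>s_0$. Write $\varrho=\varrho(x_j)$ and $p=\lfloor\ell^{0.1}\rfloor$. For $|i-j|\le p$ the site $x_i$ is heavy and $g_i\ge\ell^{-0.45}$. Also
\begin{equation}\label{e:spread}
\varrho\,|x_i-x_j|\ge c\ell^{-0.04}|i-j|\qquad\text{whenever }|x_i-x_j|\le CW^2 .
\end{equation}
Suppose that $|i-j|\le p$, that $x_i$ is active, and that no shift has yet exceeded $x_i+1/\ell$. Then every charge is nearer to $x_i$ than to any later site. From step $t(x_j-2W)$ on, Lemma~\ref{l:weights} and Proposition~\ref{p:field} give
\begin{equation}\label{e:decay}
u_k/u_i\le C\vp^2\exp\big(-c\varrho\ell\min(x_k-x_i,N^{1/2})\big),\qquad k>i .
\end{equation}

\begin{lemma}\label{l:good}
Let $j$ be good, with $x_j>s_0$. Then stage $j$ is the next right stage after stage $j-1$. When it begins, the active sites on the right are $x_j,x_{j+1},\dots$, and no shift has exceeded $x_{j-1}+1/\ell$. Its own shifts lie in $[x_j-CW,x_j+1/\ell]$, and
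\begin{equation}\label{e:nbar}
n_j\le\bar n(g_j),\qquad\bar n(g):=C+C\log^+(1/g).
\end{equation}
\end{lemma}

\begin{proof}
In the situation of \eqref{e:decay}, Lemma~\ref{l:third} gives $s\le x_i+\exp(-\ell^{1/2})$. So for $|i-j|\le p$ no shift exceeds $x_i+1/\ell$ while $x_i$ is active. In particular these sites are removed in increasing order.

Put $y=x_{j-2}+1/\ell$. Suppose that a site $x<x_{j-p}$ on the right is still active at step $t(y)$. Then $Y=y-x\le W$ by Proposition~\ref{p:interval} and Corollary~\ref{c:narrow}, and $\varrho Y\ge c\ell^{0.06}$ by \eqref{e:spread}. Between $t(x)$ and $t(y)$, \eqref{e:decay} with $i=j-1$ shows that $\mu((y+Y,\infty))\le N^{-4}$. By \eqref{e:count} and \eqref{e:spread}, the number $Q$ in Lemma~\ref{l:behind} is at most $\ell^{0.05}\varrho Y$. That lemma, with $Y_0=Y/2$, and Proposition~\ref{p:field} now give
\[
c\varrho\ell\le C\varrho\,(\ell^{0.05}+\ell^{0.94}),
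\]
which is false. Together with Corollary~\ref{c:narrow}, this proves everything except \eqref{e:nbar}.

At the start of stage $j$ we have $m_-\le Cu_j$, and each of its charges divides $m_-/u_j$ by at least $N$. After $O(1)$ steps the left side has $\mu$-mass at most $N^{-10\alpha}$. Then \eqref{e:decay} gives $V\le(x_{j+1}-x_j)\E^{-c\ell g_j}+N^{-4\alpha}$, with $V$ as in Lemma~\ref{l:length}. Iterate \eqref{e:quad} with $d=0$ and $d'=x_{j+1}-x_j$.
\end{proof}

By \eqref{e:bad}, \eqref{e:nbar} and the bound on $\sum_i\pi_i$,
\begin{equation}\label{e:ui}
\text{$n_j$ is uniformly integrable when $j$ is uniformly distributed.}
\end{equation}
In particular $T\le CN$.

\section{Adding probability}\label{s:prob}

We now assume Condition~\ref{c:loc} as well. The matrices are still deterministic, and the randomness comes from the choice of an index. Pass to a subsequence along which $s_0/N$ converges. Fix an interval of indices $I=[pN,p'N]$, $p'<1$, whose sites exceed $s_0+\eta N$ for some fixed $\eta>0$. Let $j$ be uniform in $I$. Constants may now depend on $I$, and $o(1)$ terms that depend on $j$ are understood in probability. With probability tending to one, $j$ and any fixed number of its neighbors are good.

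Let $q_j=n_j-1$ be the number of charges of stage $j$, and put
\begin{equation}\label{e:theta}
\theta_j=(\mathcal K*q)_j,\qquad \mathcal K_k=\frac1{\ell k}\,\mathbf 1\{W^2\le k\le N/\vp\}.
\end{equation}
The kernel $\mathcal K$ has total mass $1-o(1)$. So $\theta_j$ is uniformly integrable, and $\theta_{j+1}-\theta_j=o(1)$.

\begin{lemma}\label{l:ratio}
We have $\theta_j\ge c-o(1)$. At the start of stage $j$,
\[
u_{i+1}/u_i=N^{-2\theta_jg_i+o(1)},\qquad i=j,\,j+1 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:weights},
\[
\tfrac12\log\frac{u_i}{u_{i+1}}=\sum_s\log\Big(1+\frac{x_{i+1}-x_i}{x_i-s}\Big)+o(\ell).
\]
Let $W^2\le k\le N/\vp$. By Corollary~\ref{c:narrow}, stage $j-k$ is complete, and its charges lie at distance $(1+o(1))k/\varrho(x_j)$ from $x_i$. These charges contribute $(\theta_jg_i+o(1))\ell$.

Every other charge is within $CW^2$ of $x_j$ or farther than $cN/\vp$. Fix a charge $s$, and sum $1/(x_j-s)$ over the good $j\in I$ whose stage comes after it. By Lemma~\ref{l:good} and \eqref{e:spread}, the sites within $CW^2$ give at most $C\ell^{0.04}\log W$. The sites farther than $cN/\vp$ give at most $C\log\vp$. There are at most $CN$ charges, so on average over $j$ the other charges produce a field $O(\ell^{0.05})$.

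This proves the formula. It also shows that the field at $x_j$ is $(\theta_j+o(1))\varrho(x_j)\ell$, and Proposition~\ref{p:field} gives the lower bound.
\end{proof}

Three quantities describe the influence of the left end. At the start of stage $j$ put
\[
\Delta_j=\frac{\log(u_j/m_-)}{2\ell},\qquad v_j=\frac{\log\operatorname{Var}_-}{2\ell},
\]
where $\operatorname{Var}_-$ is the variance of the normalized left part of $\mu$. The values $\Delta_j=\infty$ and $v_j=-\infty$ are allowed, and both are taken if the left part is empty. Let $\chi_j=1$ if a left stage occurs between stages $j-1$ and $j$, and $\chi_j=0$ otherwise.

Along a further subsequence, the sequence $(g,q,\theta,\Delta,v,\chi)_{j+i}$, $i\in\mathbb Z$, converges in distribution to a stationary sequence $(g_i,q_i,\theta,\Delta_i,v_i,\chi_i)$. Here $\theta\in[c,\infty)$ does not depend on $i$, and $\Delta_i\in[0,\infty]$. By Skorokhod's theorem we may treat the convergence as almost sure. The gap sequence of $\mathrm{Sine}_\beta$ is ergodic, so $(g_i)$ has this same law on almost every ergodic component. In particular it is independent of $\theta$.

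\begin{lemma}\label{l:wall}
Almost surely,
\begin{equation}\label{e:walk}
\Delta_{i+1}=\Delta_i+q_i-\theta g_i,
\end{equation}
$\chi_i=0$, and $v_i=v$ does not depend on $i$. For every finite shift-invariant random variable $\xi$, almost surely $\Delta_i\notin\xi+\mathbb Z$.
\end{lemma}

\begin{proof}
Each charge of stage $j$ multiplies $u_{j+1}$ by $N^{o(1)}$ and $m_-$ by $N^{-2+o(1)}$. So just after this stage
\begin{equation}\label{e:after}
\frac{\log(m_+/m_-)}{2\ell}=\Delta_j+q_j-\theta_jg_j+o(1).
\end{equation}
This proves \eqref{e:walk} when $\chi_{i+1}=0$.

To treat changes of side, consider
\[
\Gamma=\log\min(m_-,m_+)+2Q\ell,
\]
where $Q$ is the current number of charges. Choose a generic $y\in[s_0+\eta N/3,s_0+2\eta N/3]$ such that $\sum_s\log^+(N/|y-s|)\le CN$, the sum being over all the charges of the run. Such a $y$ exists by averaging. Follow $\Gamma$ from step $t(y)$ for as long as both sides are nonempty. Initially $\Gamma\le CN$ by \eqref{e:passage}, and always $\Gamma\ge-CN$ by \eqref{e:weights}.

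Before a right step, $\Gamma=\log m_-+2Q\ell+O(1)$, and the step changes $\log m_-+2Q\ell$ by $O(1)$. So the step raises $\Gamma$ by at most $C$. If $m_+\le N^{-\delta}m_-$ after it, the step lowers $\Gamma$ by at least $\delta\ell-C$. The same holds for left steps. Since $T\le CN$, only $O(N/\delta\ell)$ steps leave their own side lighter than the other by a factor $N^\delta$.

Suppose that $\chi_{j+1}=1$. Then $m_-\ge m_+/4$ just after stage $j$, and $m_+\ge m_-/4$ just before stage $j+1$. Outside a set of $o(N)$ indices we therefore have $m_+/m_-=N^{o(1)}$ at both times. By \eqref{e:after}, both sides of \eqref{e:walk} vanish when $\chi_{i+1}=1$. This proves \eqref{e:walk}.

Suppose that $\Delta_0\in\xi+\mathbb Z$ with positive probability. By Poincar\'e recurrence there is $k\ge1$ such that $\Delta_k-\Delta_0\in\mathbb Z$ with positive probability. The $q_i$ are integers, so $\theta(g_0+\dots+g_{k-1})\in\mathbb Z$ on this event. This is impossible, because the sum of the gaps has a density and is independent of $\theta$.

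Taking $\xi=0$ gives $\chi_i=0$. Finally, a right step changes the ratios of the left weights, and hence $\operatorname{Var}_-$, by bounded factors. So $v_{i+1}=v_i$.
\end{proof}

\begin{lemma}\label{l:exponent}
Put $\hat q_i=\nu(\theta,g_i,g_{i+1})-1$. Almost surely $q_i\ge\hat q_i$, with equality if $\Delta_i>10\alpha$.
\end{lemma}

\begin{proof}
Take $i=0$ and put the origin at $x_j$. Write $\mu_{j+1}/\mu_j=N^{-2X_k}$ after $k$ steps of stage $j$, before any deflation. By Lemmas~\ref{l:good} and~\ref{l:ratio},
\[
X_0=\theta g_0+o(1),\qquad X_{k+1}=X_k+\ell^{-1}\log(1/|s|)+o(1),
\]
where $s$ is the shift of the next step. Throughout the stage $u_{j+2}/u_{j+1}=N^{-2\theta g_1+o(1)}$ and $\mu_j\ge c$.

Multiply \eqref{e:heine} by $m^2$ and write the result as $P_2x^2-P_1x+P_0$. The coefficient $P_0$ is a sum over pairs of sites other than $x_j$. Split it according to whether both, one or none of the two sites are on the right. By \eqref{e:decay},
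\begin{equation}\label{e:P0}
P_0=u_{j+1}u_{j+2}N^{o(1)}-m_-u_{j+1}N^{3+o(1)}+m_-^2\operatorname{Var}_-N^{2+o(1)}.
\end{equation}
For $r=1,2$, the limit of $\log(u_{j+r}/m_-)/2\ell$ lies in $\Delta_r+\mathbb Z$, by \eqref{e:walk}. So the negative term can be of the same polynomial order as the first term only if $\Delta_2\in\frac12+\mathbb Z$, and as the third only if $\Delta_1\in v+\frac12+\mathbb Z$. Lemma~\ref{l:wall} excludes both. There is therefore no cancellation, and
\[
|P_0|\ge N^{-o(1)}u_{j+1}(u_{j+2}+m_-N^3).
\]
Since $|s|\le CW$, we also have
\[
P_2|s'|\le|P_1|+P_2|s|\le N^{o(1)}u_j(u_{j+1}+m_-N^3).
\]
Hence $|s|=|P_0|/(P_2|s'|)\ge N^{-o(1)}u_{j+2}/u_j$. In other words,
\begin{equation}\label{e:cubic}
X_{k+1}\le3X_k+2\theta g_1+o(1),\qquad\text{so that}\qquad X_n\le\theta\big(3^ng_0+(3^n-1)g_1\big)+o(1).
\end{equation}
After $n$ steps $b_1\ge N^{-X_n-o(1)}$, and deflation requires $b_1\le\he=N^{1-\alpha+o(1)}$. This proves $q_0\ge\hat q_0$.

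Now let $\Delta_0>10\alpha$, so that $m_-\le N^{-20\alpha}u_j$ throughout the stage. Then $b_1\le N^{-X_k+o(1)}+N^{-5\alpha}$. If $X_k\ge\alpha$, the stage ends after at most $\max(k,1)$ steps. If $X_k\le\alpha$, then $P_1$ and $P_2$ are both $u_ju_{j+1}N^{o(1)}$. The larger root thus has modulus at least $N^{-o(1)}$, while $|s|\le|a_1|+b_1\le N^{-X_k+o(1)}$. So $s$ is the smaller root, and \eqref{e:P0} gives
\[
|s|\le2|P_0|/P_1\le N^{o(1)}u_{j+2}/u_j+N^{-10\alpha}.
\]
Hence equality holds in \eqref{e:cubic} until $X$ exceeds $\alpha$. Almost surely $\theta(3^ng_0+(3^n-1)g_1)\ne\alpha-1$ for all $n$. Therefore $q_0=\hat q_0$.
\end{proof}

The left end can thus only slow the algorithm down, and only when $\Delta_i\le10\alpha$. We now show that it does not do so.

\begin{lemma}\label{l:free}
Almost surely $q_i=\hat q_i$.
\end{lemma}

\begin{proof}
Work on an ergodic component, where $\theta$ is constant. If $\Delta_i=\infty$ there, Lemma~\ref{l:exponent} applies. Otherwise $(\Delta_i)$ is finite and stationary, and \eqref{e:walk} and the ergodic theorem give $\mathbb Eq_0=\theta$. Since $q_0\ge\hat q_0$ and $\mathbb E\hat q_0=f(\theta)$, it suffices to exclude $f(\theta)<\theta$.

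In that case the walk with increments $\hat q_i-\theta g_i$ has negative drift, and we compare $\Delta$ with the associated queue, as in \cite{Lin}. Almost surely $\Delta_i\le10\alpha$ for some $i<0$. Otherwise $\Delta_{-n}\to\infty$, contrary to stationarity. Considering the last such $i$, and using \eqref{e:nbar}, we get
\[
\Delta_0\le Z:=10\alpha+\bar n(g_{-1})+\sup_{i<0}\Big(\bar n(g_i)+\sum_{i<k<-1}(\hat q_k-\theta g_k)\Big).
\]
The variable $Z$ is finite, and it is a function of $g_{-1},g_{-2},\dots$ alone. Since $\Delta_1\ge0$, we obtain $\theta g_0\le Z+\bar n(g_0)$. This bounds $g_0$ by a finite function of the earlier gaps, which contradicts \eqref{e:tol}.
\end{proof}

It remains to identify $\theta$. The logarithmic average \eqref{e:theta} is asymptotically a positive operator, while $f$ is nonincreasing. Together these facts exclude oscillations of the density of charges.

\begin{lemma}\label{l:fixed}
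Almost surely $\theta=\theta_*$.
\end{lemma}

\begin{proof}
Put $\psi_j=f(\max(\theta_j,c))-\theta_*$ for $j\in I$, with $c$ from Lemma~\ref{l:ratio}, and $\psi_j=0$ otherwise. This sequence is bounded. By Lemma~\ref{l:free}, the ergodic theorem and \eqref{e:ui}, the average of $q-\theta_*-\psi$ over $[j,j+K]$ tends to zero in $L^1$, as $N\to\infty$ and then $K\to\infty$. For fixed $K$, a translation by at most $K$ changes $\mathcal K$ by $o(1)$ in total variation. Hence
\begin{equation}\label{e:conv}
\theta_j-\theta_*=(\mathcal K*\psi)_j+o(1)\qquad\text{in }L^1 .
\end{equation}

The even part of $\mathcal K$ differs by $o(1)$ in total variation from the kernel
\[
\frac1{2\ell}\,\frac{\E^{-|k|/N}}{1+|k|}=\frac1{2\ell}\int_0^\infty\E^{-t}\,\E^{-|k|(t+1/N)}\,\D t ,
\]
which is positive definite. So $\sum_j\psi_j(\mathcal K*\psi)_j\ge-o(N)$. By \eqref{e:conv},
\[
\mathbb E\big[(f(\theta)-f(\theta_*))(\theta-\theta_*)\big]\ge0 .
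\]
The integrand is nonpositive, so it vanishes, and $f(\theta)=\theta_*$ almost surely. Thus $\psi_j\to0$ in $L^1$, and \eqref{e:conv} gives $\theta=\theta_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Proposition~\ref{p:course}]
Consider first a sequence of matrices satisfying Conditions~\ref{c:eig}--\ref{c:loc}. By Lemmas~\ref{l:free} and~\ref{l:fixed}, the empirical distribution of $(n_j)_{j\in I}$ converges to the law of $\nu(\theta_*,g_0,g_1)$. The gap sequence is reversible, so the same holds for intervals to the left of $s_0$. Such intervals cover all but an arbitrarily small proportion of the indices, and the limit does not depend on the subsequences chosen. This proves the convergence of the histogram. By \eqref{e:ui} the means converge as well, so
\[
\frac1N\sum_{pN\le j\le p'N}n_j\longrightarrow(p'-p)(1+f(\theta_*))=(p'-p)\,\kappa_\beta(\alpha).
\]
By monotonicity this is uniform in $0\le p\le p'\le1$. By Proposition~\ref{p:interval}, the removed sites are at all times those in the hull, up to $O(N^{0.4})$ exceptions. A step on a matrix of order $n$ uses $n-1$ rotations. This proves both statements for the given sequence.

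Now let $H$ be random, and suppose that one of the conclusions fails by a fixed amount with probability at least $\eta>0$ along a subsequence. Condition~\ref{c:loc} and the other limits need only be checked on countably many intervals and test functions. By Theorem~\ref{t:rmt} and a diagonal argument, we can therefore select one realization for each large $N$ in the subsequence, so that Conditions~\ref{c:eig}--\ref{c:loc} hold and the conclusion fails. This is a contradiction.
\end{proof}

\appendix

\section{Wigner and invariant ensembles}\label{s:ens}

\begin{definition}[WE, $\beta=1$]
Let $H=N^{-1/2}(X_{ik})$ be real symmetric, with independent entries on and above the diagonal. The entries above the diagonal have a common subgaussian law with mean $0$ and variance $1$. The diagonal entries have a common subgaussian law with mean $0$ and positive variance. Neither law depends on $N$, and both may be discrete.
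\end{definition}

\begin{definition}[IE, $\beta=2$]
Let $H$ be complex Hermitian, with density proportional to $\E^{-N\operatorname{tr}V(H)}$. After an affine change of variable, $V$ is required to be one-cut regular in the sense of \cite[Assumptions 1.1]{CFLW}. That is, $V$ is real on the real line and analytic in a strip around it, in which $\operatorname{Re}V(z)/\log|z|\to\infty$. Its equilibrium density has the form stated in Section~\ref{s:rmt}, and the Euler--Lagrange inequality is strict outside the support.
\end{definition}

\end{document}
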